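\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\AAA}{\mathcal A}
\newcommand{\WW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathbb C}
\newcommand{\Han}{\operatorname{Han}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The $H^p$ scale of a complete Pick space]{A capacitary strong type inequality and the $H^p$ scale of a complete Pick space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the spaces $\HH^p$, $1\le p<\infty$, that Aleman, Hartz, McCarthy and Richter attached to a complete Pick space $\HH$ by abstract interpolation. The $p$-th power of the norm of $h$ is comparable to $\langle |M_h|^p1,1\rangle$, where $M_h$ is multiplication by $h$. The case $p=1$ gives an intrinsic description of the weak product $\HH\odot\HH$, in particular for the Dirichlet and Drury--Arveson spaces. We also obtain a Riesz type factorization, the multipliers between these spaces, and the analogue of P.~Jones's interpolation theorem. The proofs rest on a capacitary strong type inequality and on majorants with positive real part.
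\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a set and let $\HH$ be a Hilbert space of functions on $X$, with norm $\|\cdot\|$ and reproducing kernel $k$. Throughout, $\HH$ is a normalized \emph{complete Pick space}. This means that
$$k(x,y)=\frac1{1-\langle B(x),B(y)\rangle_{\ell^2}},$$
where $B$ maps $X$ into the open unit ball of $\ell^2$ and vanishes at some point $x_0$. Examples are the Hardy space $H^2$, the Drury--Arveson spaces $H^2_d$, $1\le d\le\infty$, and the Dirichlet space $\DD$ of holomorphic functions on the unit disc $\mathbb D$ with $\|f\|^2=\sum_n(n+1)|\hat f(n)|^2<\infty$; see \cite{AM}. We write $\MM$ for the multiplier algebra of $\HH$.

The part of $H^1$ is played by the weak product $\HH^1=\HH\odot\HH$, normed by
$$\|h\|_{\HH^1}:=\inf\Big\{\sum_n\|f_n\|\|g_n\|:\ h=\sum_nf_ng_n\Big\}.$$
Its dual is the space $\Han$ of those $b\in\HH$ for which $|\langle \varphi f,b\rangle|\le C\|\varphi\|\|f\|$ whenever $\varphi\in\MM$ and $f\in\HH$ (see \cite{AHMR2}). In \cite{AHMR3}, Aleman, Hartz, McCarthy and Richter completed the scale by complex interpolation:
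$$\HH^p:=[\HH^1,\Han]_{1-1/p},\qquad 1<p<\infty .$$
For $\HH=H^2$ these are the usual Hardy spaces.

These definitions give no practical way to decide whether a function belongs to $\HH^p$. For the Dirichlet space, the problem of describing the weak product intrinsically, along with the spaces between it and its dual, goes back to Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW2}, who had identified that dual in \cite{ARSW1}. Further results on $\DD\odot\DD$ are in \cite{RS}. For general $\HH$, every element of $\HH^1$ is a single product \cite{JM,Ha}, and the multiplier algebra of $\HH^1$ is $\MM$ \cite{CH,Ha}. In \cite{AHMR3} it is shown that $\HH^2=\HH$ and that $\HH^{p'}$ is dual to $\HH^p$, and sharp pointwise bounds are given. As far as we know, no formula for the norm has been found when $p\ne2$, even for $\DD$ or $H^2_2$.

In this paper we give such a formula for every complete Pick space and every $1\le p<\infty$. For a function $h$ on $X$, let $M_h$ be the closed operator $f\mapsto fh$ with domain $\{f\in\HH: fh\in\HH\}$. If this domain is dense, let $\sigma_h$ be the spectral measure of $|M_h|=(M_h^*M_h)^{1/2}$ at the constant function $1$, and put
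$$[h]_p^p:=\langle|M_h|^p1,1\rangle=\int_{[0,\infty)}\lambda^p\,d\sigma_h(\lambda),\qquad 0<p<\infty.$$
Otherwise put $[h]_p=\infty$.

\begin{theorem}\label{main}
Let $1\le p<\infty$. A function $h:X\to\CC$ belongs to $\HH^p$ if and only if $[h]_p<\infty$. Moreover,
$$\|h\|_{\HH^p}\simeq[h]_p,$$
with constants that depend only on $p$.
\end{theorem}

For $p<2$ the quantity $[h]_p$ can be computed from a family of quadratic minimum problems. Set
$$\Gamma_h(t):=\inf_{g\in\HH}\big\{\|1-g\|^2+t^{-2}\|gh\|^2\big\},\qquad t>0 .$$
We shall see in Section \ref{sec3} that
\begin{equation}\label{gammaformula}
[h]_p^p=\frac2\pi\sin\frac{\pi p}2\int_0^\infty\Gamma_h(t)\,t^{p-1}dt,\qquad 0<p<2.
\end{equation}
In particular, $\|h\|_{\HH\odot\HH}\simeq\int_0^\infty\Gamma_h(t)\,dt$ with absolute constants. For even $p$ the formula is algebraic. For example, for a polynomial $h$ and $\HH=\DD$,
$$\|h\|_{\HH^4}^4\simeq\|M_h^*h\|^2=\sum_{n\ge0}\frac1{n+1}\Big|\sum_{m\ge0}(m+n+1)\hat h(m+n)\overline{\hat h(m)}\Big|^2 .$$

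Our method comes from the work of Ooi and Phuc \cite{OP} on a conjecture of D.~R.~Adams that extends Maz'ya's capacitary strong type inequality. We borrow three ideas from it.
\begin{itemize}
\item A function lies in the Choquet space $L^q({\rm cap}_{\alpha,s})$ exactly when it lies below a power $(I_\alpha f)^{s/q}$ of the Riesz potential of some $f\in L^s$ \cite[Theorem 6.2]{OP}.
\item This majorant can be replaced by an $A_1$ weight, which makes duality and weighted inequalities available \cite[Theorems 1.6 and 6.7]{OP}.
\item An estimate can be closed by using the majorant of the function itself as the weight and absorbing a power of the unknown norm \cite[Section 3]{OP}.
\end{itemize}
A complete Pick space has no order structure, so level sets and majorants must be defined differently. The capacity of the set where $h$ exceeds $t$ is replaced by
$$C_h(t):=\inf\big\{\|v\|^2:\ v\in\HH,\ \|(1-v)h\|_\MM\le t\big\}.$$
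Note that an admissible $v$ satisfies $|v|\ge\frac12$ on $\{|h|\ge2t\}$. The corresponding Choquet integral is
$$\|h\|_{C_p}^p:=\int_0^\infty C_h(t)\,t^{p-1}dt .$$
Positive potentials are replaced by the following functions.

\begin{definition}
The Herglotz class $\AAA$ consists of the functions $W$ on $X$ such that $\Re W>0$ and the kernel $(W(x)+\overline{W(y)})k(x,y)$ is positive semidefinite. Let $\WW:=\{W\in\AAA\cap\HH:\|W\|\le1\}$. For $0<p<\infty$, $O_p$ is the space of functions $h$ with
$$\|h\|_{O_p}:=\inf_{W\in\WW}\|hW^{-2/p}\|_\MM<\infty .$$
\end{definition}

\begin{theorem}\label{three}
Let $0<p<\infty$. For every $h:X\to\CC$,
$$[h]_p\simeq\|h\|_{C_p}\simeq\|h\|_{O_p}.$$
\end{theorem}

Together with Theorem \ref{main}, this is a Riesz type factorization: the elements of $\HH^p$ are exactly the functions $\varphi W^{2/p}$ with $\varphi\in\MM$ and $W\in\AAA\cap\HH$. It also extends the scale to $p<1$.

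For $\HH=H^2$, a theorem of Jones \cite{Jo} allows one to replace $\Han=BMOA$ by $H^\infty$ in the definition of the scale. The same is true in general, for both interpolation methods.

\begin{theorem}\label{jones}
Let $1<p<\infty$ and $\theta=1-1/p$. Then, with equivalent norms,
$$[\HH^1,\MM]_\theta=(\HH^1,\MM)_{\theta,p}=\HH^p .$$
In particular, $[\HH\odot\HH,\MM]_{1/2}=\HH$.
\end{theorem}

The multiplicative structure of the scale is also the classical one.

\begin{theorem}\label{mult}
Let $1\le q<s<\infty$ and $1/p=1/q-1/s$.

{\rm(i)} $\|fg\|_{\HH^q}\lesssim\|f\|_{\HH^p}\|g\|_{\HH^s}$, and each $h\in\HH^q$ is a single product $fg$ with $\|f\|_{\HH^p}\|g\|_{\HH^s}\lesssim\|h\|_{\HH^q}$.

{\rm(ii)} The pointwise multipliers from $\HH^s$ to $\HH^q$ are exactly the elements of $\HH^p$. The pointwise multipliers of $\HH^q$ are exactly the elements of $\MM$.

{\rm(iii)} If $\varphi\in\MM$, then $M_\varphi^*$ is bounded in the norm of $\HH^s$.
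\end{theorem}

For $q=1$, the second assertion of (ii) is the result of \cite{CH,Ha} quoted above.

Finally, for the Dirichlet space we turn Theorem \ref{main} into a real-variable test that involves only $|h'|$. For $V\ge0$ on $\mathbb D$, let
$$S(V):=\inf\Big\{\|\chi\|_{W^{1,2}(\mathbb D)}^2+\int_{\mathbb D}|1-\chi|^2V\,dA:\ \chi\in W^{1,2}(\mathbb D)\Big\}.$$
This is a version of the scattering length of \cite{KL}.

\begin{theorem}\label{dirichlet}
For every holomorphic function $h$ on $\mathbb D$,
$$\|h\|_{\DD\odot\DD}\simeq|h(0)|+\int_0^\infty S(t^{-2}|h'|^2)\,dt .$$
\end{theorem}

Besides \cite{OP}, the proofs owe two ideas to the classical theory. Analytic cut-off functions were used by Bourgain and Kislyakov to interpolate Hardy spaces (see \cite{Ki}). The reduction of $L^p$ bounds to weighted $L^2$ bounds by means of a majorant is due to Rubio de Francia. The weighted bound that we need is supplied by a theorem of Kato \cite{Ka}.

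\medskip
\noindent{\bf Notation.} We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on the exponents involved and never on $\HH$. We write $A\simeq B$ if $A\lesssim B\lesssim A$. The norm of a function that lies outside the space in question is $+\infty$. Powers are principal powers on $\CC_+=\{\Re\zeta>0\}$.

\section{Complete Pick spaces}

We have $1=k(\cdot,x_0)$, so $\|1\|=1$ and $\langle f,1\rangle=f(x_0)$. The kernel functions are multipliers, so $\MM$ is dense in $\HH$. For $h:X\to\ell^2$, we denote by $\|h\|$ the norm in $\HH\otimes\ell^2$ and by $\|h\|_\MM$ the norm of the operator $f\mapsto fh$ from $\HH$ to $\HH\otimes\ell^2$. With this convention $[h]_p$, $\Gamma_h$ and $C_h$ also make sense for $\ell^2$-valued $h$.

Both $\|\cdot\|$ and $\|\cdot\|_\MM$ are lower semicontinuous under pointwise convergence. If contractive multipliers $m_\varepsilon$ tend to $1$ pointwise, then $m_\varepsilon f\to f$ weakly, and hence in norm, for each $f\in\HH$. We shall also use the identity
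\begin{equation}\label{ident}
\|(1-u)f\|^2+\|f\|^2-\|uf\|^2=2\Re\langle(1-u)f,f\rangle,\qquad u\in\MM,\ f\in\HH.
\end{equation}
In particular, $\|1-u\|^2\le2\Re(1-u(x_0))$ if $\|u\|_\MM\le1$.

We need three known results.

\begin{theorem}[\cite{MT}]\label{MT}
If a closed subspace of $\HH\otimes\ell^2$ is invariant under $\MM$, then the orthogonal projection onto it equals $M_\Theta M_\Theta^*$ for a contractive operator-valued multiplier $\Theta$.
\end{theorem}

\begin{theorem}[\cite{Ha}]\label{CR}
If $\Phi=(\varphi_n):X\to\ell^2$, then $\|\sum_n\varphi_nf_n\|^2\le\|\Phi\|_\MM^2\sum_n\|f_n\|^2$ for all $f_n\in\HH$.
\end{theorem}

\begin{theorem}[\cite{AHMR3}]\label{scale}
We have $\HH^2=\HH$, and so, by reiteration, $\HH^p=[\HH^1,\HH]_{2-2/p}$ for $1<p<2$. For $2<p<\infty$ we have $\HH^p\subset\HH$, and for every $b\in\HH$,
$$\|b\|_{\HH^p}\simeq\sup\big\{|\langle f,b\rangle|:\ f\in\HH,\ \|f\|_{\HH^{p'}}\le1\big\}.$$
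\end{theorem}

We turn to the class $\AAA$. For a multiplier $W$, the kernel condition in its definition says that $\Re M_W\ge0$. In general, $W\in\AAA$ if and only if $\omega=(W-1)/(W+1)$ is a contractive multiplier with values in $\mathbb D$. Apply von Neumann's inequality to $rM_\omega$ and let $r\to1$. This gives
\begin{equation}\label{vN}
\|F(W)\|_\MM\le\sup_{\CC_+}|F|
\end{equation}
for holomorphic $F$. Hence $F(W)\in\AAA$ whenever $F$ maps $\CC_+$ into itself. Also, for $y\in\mathbb R$ and $s,c>0$,
\begin{equation}\label{bip}
\|W^{iy}\|_\MM\le e^{\pi|y|/2},\qquad\Big\|\Big(\frac s{s+W}\Big)^c\Big\|_\MM\le1,\qquad\Big\|\Big(\frac W{s+W}\Big)^c\Big\|_\MM\le1.
\end{equation}

The next lemma is a case of McIntosh's quadratic estimates \cite{Mc}.

\begin{lemma}\label{square}
Let $W\in\AAA$, and let $\eta$ be holomorphic on $\CC_+$ with $|\eta(\zeta)|\le C\min(|\zeta|^\delta,|\zeta|^{-\delta})$ for some $\delta>0$. Then for $f\in\HH$ and $(g_s)\in L^2(ds/s;\HH)$,
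$$\int_0^\infty\|\eta(W/s)f\|^2\frac{ds}s\le C_\eta\|f\|^2,\qquad\Big\|\int_0^\infty\eta(W/s)g_s\frac{ds}s\Big\|^2\le C_\eta\int_0^\infty\|g_s\|^2\frac{ds}s .$$
The integral inside the norm is taken pointwise on $X$.
\end{lemma}

\begin{proof}
The function $\zeta\mapsto(\eta(\zeta/s))_{s>0}$ is bounded and holomorphic on $\CC_+$, with values in $L^2(ds/s)$. By the existence of unitary dilations, \eqref{vN} holds for column-valued and for row-valued $F$. These two cases are the two estimates.
\end{proof}

\begin{lemma}\label{lines}
Let $W,V\in\AAA$ and $0<c\le d$. For every function $h$,
$$\|hW^cV^{-c}\|_\MM\le C_d\,\|h\|_\MM^{1-c/d}\,\|hW^dV^{-d}\|_\MM^{c/d}.$$
In particular, $\|W^cV^{-c}\|_\MM\le C_c\|W/V\|_\MM^c$ for all $c>0$.
\end{lemma}

\begin{proof}
Let $f\in\HH$ and $\kappa=\sum_ic_ik(\cdot,x_i)$ be unit vectors, the sum being finite. The function
$$z\mapsto e^{z^2}\sum_i\bar c_i\,(fhW^{dz}V^{-dz})(x_i)$$
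is bounded and holomorphic on the strip $0\le\Re z\le1$. By \eqref{bip}, it is at most $C_d\|h\|_\MM$ on the left boundary line and at most $C_d\|hW^dV^{-d}\|_\MM$ on the right one. Apply the three lines theorem at $z=c/d$, and take the supremum over $f$ and $\kappa$. For the last assertion, take $h=1$ and an integer $d\ge c$.
\end{proof}

For $1<\beta<2$, let $\WW_\beta$ be the set of $W\in\WW$ of the form $W=Y^{1/\beta}$ with $Y\in\AAA$ and $1/Y\in\MM$. Let $\WW_\beta^0$ be the subset on which, in addition, $Y\in\MM$. These classes take the place of $A_1$ weights.

\begin{lemma}\label{kato}
If $W\in\WW_\beta^0$ and $0\le\alpha<\beta/2$, then $\|M_{W^\alpha}^*f\|\simeq\|W^\alpha f\|$ for all $f\in\HH$.
\end{lemma}

\begin{proof}
Kato's theorem \cite[Theorem 1.1]{Ka} states that if $A$ is maximal accretive and $0\le\gamma<1/2$, then $\|A^{*\gamma}f\|\simeq\|A^\gamma f\|$, with constants depending only on $\gamma$. Take $A=M_Y$, which is bounded and invertible, and $\gamma=\alpha/\beta$.
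\end{proof}

\section{A capacitary strong type inequality and majorants}\label{sec3}

In this section $h$ takes values in $\ell^2$. The first lemma is a variant of the factorization of $f\in\HH$ into a quotient of multipliers (see \cite{AHMR1}). What matters here is the dependence on $t$.

\begin{lemma}\label{cutoff}
Suppose that $M_h$ is densely defined, and let $u_t:=t^2(t^2+M_h^*M_h)^{-1}1$ for $t>0$. Then
\begin{equation}\label{column}
\|u_tf\|^2+t^{-2}\|u_thf\|^2\le\|f\|^2,\qquad f\in\HH,
\end{equation}
and
\begin{equation}\label{gamma}
\Gamma_h(t)=\|1-u_t\|^2+t^{-2}\|u_th\|^2=1-u_t(x_0)=\int\frac{\lambda^2}{t^2+\lambda^2}\,d\sigma_h(\lambda).
\end{equation}
\end{lemma}

\begin{proof}
The graph of $t^{-1}M_h$ is a closed $\MM$-invariant subspace of $\HH\oplus(\HH\otimes\ell^2)$. The projection of $(1,0)$ onto it is $(u_t,t^{-1}u_th)$, and the squared distance from $(1,0)$ to it is $\Gamma_h(t)$. This gives \eqref{gamma}.

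Write $(1,0)=1\otimes e$ with $|e|=1$, and take $\Theta$ from Theorem \ref{MT}. Then $M_\Theta^*(1\otimes e)=1\otimes\xi$, where $\xi=\Theta(x_0)^*e$ and $|\xi|\le1$. Hence $(u_tf,t^{-1}u_thf)=M_\Theta(f\otimes\xi)$, and \eqref{column} follows.
\end{proof}

Integrating \eqref{gamma} against $t^{p-1}dt$ gives \eqref{gammaformula} when $M_h$ is densely defined. If it is not, then $1$ lies outside the closure of its domain, since that closure is $\MM$-invariant. In that case $\inf_t\Gamma_h(t)>0$, and both sides of \eqref{gammaformula} are infinite.

We can now prove the capacitary strong type inequality.

\begin{proposition}\label{CSI}
For $0<p<\infty$ we have $\|h\|_{C_p}\lesssim[h]_p$.
\end{proposition}

\begin{proof}
Assume that $[h]_p<\infty$, and fix an integer $N>p/4$. There are constants $\gamma_j$ such that
$$r(\mu):=\prod_{j=1}^N\frac\mu{j+\mu}=1-\sum_{j=1}^N\gamma_j\frac j{j+\mu}.$$
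Put $v=r(t^{-2}M_h^*M_h)1$. Then $1-v=\sum_j\gamma_ju_{t\sqrt j}$. By \eqref{column}, $\|(1-v)h\|_\MM\le Kt$ with $K=\sum_j|\gamma_j|\sqrt j$. Therefore
$$C_h(Kt)\le\|v\|^2\le\int\min\{1,(\lambda/t)^{4N}\}\,d\sigma_h(\lambda).$$
Integrate against $t^{p-1}dt$ and use $0<p<4N$.
\end{proof}

The next proposition assembles the cut-off functions at all levels into a single majorant.

\begin{proposition}\label{majorant}
Let $0<p<\infty$, $1<\beta<2$ and $\|h\|_{C_p}<\infty$. Then there is $W\in\WW_\beta$ such that
$$\|hW^{-2/p}\|_\MM\lesssim\|h\|_{C_p}.$$
If $\|h\|_\MM<\infty$, then $W$ can be taken in $\WW_\beta^0$.
\end{proposition}

\begin{proof}
We may assume that $h\ne0$, and then by homogeneity that $\|h\|_{C_p}=1$. Put
$$\gamma=\frac2{p\beta},\qquad s_k=2^{k\beta},\qquad t_k=s_k^\gamma=2^{2k/p},\qquad k\ge0.$$
Since $C_h$ is nonincreasing, we can choose $g_k\in\HH$ such that, with $c_k=\|g_k\|^2$,
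$$\|(1-g_k)h\|_\MM\le t_k,\qquad\sum_k4^kc_k\lesssim1 .$$
If $\|h\|_\MM<\infty$, we take $g_k=0$ for all large $k$.

\smallskip
\emph{Step 1: construction.} The domain of $M_{g_k}$ contains $\MM$, so Lemma \ref{cutoff} applies to $g_k$. Let $a_k$ be the function it provides for $t=1$, and put $w_k=1-a_k$. By \eqref{ident}, \eqref{column} and \eqref{gamma},
\begin{equation}\label{wk}
\|w_kf\|^2+\|a_kg_kf\|^2\le2\Re\langle w_kf,f\rangle,\qquad0\le w_k(x_0)\le c_k .
\end{equation}
In particular, $\Re M_{w_k}\ge0$ and $\|w_k\|^2\le2c_k$. Also $\|w_k\|_\MM\le2$. Let $v_k=w_k+a_kg_k$, so that $1-v_k=a_k(1-g_k)$. Then
\begin{equation}\label{vk}
\|v_k\|_\MM\le3,\qquad\|(1-v_k)h\|_\MM\le t_k,\qquad\|v_kf\|^2\le4\Re\langle w_kf,f\rangle .
\end{equation}
Taking $f=1$, we see that $v_k\to0$ pointwise.

Positivity of the kernel $(w_k(x)+\overline{w_k(y)})k(x,y)$ on the set $\{x,x_0\}$ gives
$$|w_k(x)+w_k(x_0)|^2\le4k(x,x)\,w_k(x_0)\Re w_k(x),$$
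and hence $|w_k(x)|\le4k(x,x)c_k$. Since $\beta<2$, the series
$$Y:=1+\sum_{k\ge0}s_kw_k$$
converges pointwise. Its partial sums $Y_n$ are multipliers with $\Re M_{Y_n}\ge1$. Therefore $Y\in\AAA$ and $\|1/(s+Y)\|_\MM\le1/(s+1)$ for $s\ge0$. If $\|h\|_\MM<\infty$, then the sum is finite and $Y\in\MM$. We shall prove that
\begin{equation}\label{goal}
\|hY^{-\gamma}\|_\MM\lesssim1\qquad\text{and}\qquad\|Y^{1/\beta}\|\lesssim1 .
\end{equation}
A constant multiple of $Y^{1/\beta}$ is then the required $W$.

\smallskip
\emph{Step 2: a resolvent bound.} Let $R_s=s/(s+Y)$. For $g\in\HH$, $n\ge k$ and $f=g/(s+Y_n)$, we get from \eqref{vk} that
$$s_k\|v_kf\|^2\le4\Re\langle(s+Y_n)f,f\rangle=4\Re\langle g,f\rangle\le4\|g\|^2/s .$$
Letting $n\to\infty$ yields
\begin{equation}\label{vR}
\|v_kR_s\|_\MM\le2(s/s_k)^{1/2}.
\end{equation}
Fix an integer $N>2\gamma$. We claim that
\begin{equation}\label{hR}
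\|hR_s^N\|_\MM\lesssim s^\gamma,\qquad s>0.
\end{equation}
Suppose first that $s_j\le s<s_{j+1}$ for some $j\ge0$. Telescoping the powers $v_k^{N+1}$ gives, pointwise,
$$h=(1-v_j)h\sum_{i=0}^Nv_j^i+\sum_{k\ge j}(v_k-v_{k+1})h\sum_{i=0}^Nv_k^iv_{k+1}^{N-i}.$$
By \eqref{vk}, $\|(v_k-v_{k+1})h\|_\MM\le t_k+t_{k+1}$. Multiply the identity by $R_s^N$, and pair each of the $N$ factors $v_k$ or $v_{k+1}$ with one factor $R_s$. By \eqref{vR},
$$\|hR_s^N\|_\MM\lesssim s_j^\gamma+\sum_{k\ge j}s_k^\gamma(s/s_k)^{N/2}\lesssim s^\gamma .$$
For $s<1$ we have $R_s=sR_1(1+Y)/(s+Y)$ and $\|(1+Y)/(s+Y)\|_\MM\le2$. Hence $\|hR_s^N\|_\MM\lesssim s^N\le s^\gamma$, and \eqref{hR} is proved.

\smallskip
\emph{Step 3: the first bound in \eqref{goal}.} Let $\psi(\zeta)=\zeta/(1+\zeta)^2$. For $\zeta\in\CC_+$,
$$\zeta^{-\gamma}=c\int_0^\infty s^{-\gamma}(1+\zeta/s)^{-N}\psi(\zeta/s)^2\frac{ds}s$$
with a constant $c=c(\gamma,N)$. Indeed, this is a change of variable when $\zeta>0$, and both sides are holomorphic. Thus, for $f\in\HH$,
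$$hY^{-\gamma}f=c\int_0^\infty\psi(Y/s)\,\big(s^{-\gamma}hR_s^N\big)\,\psi(Y/s)f\,\frac{ds}s .$$
Apply the second estimate of Lemma \ref{square} in each coordinate, then \eqref{hR}, and then the first estimate of Lemma \ref{square}. We obtain $\|hY^{-\gamma}f\|\lesssim\|f\|$.

\smallskip
\emph{Step 4: the second bound in \eqref{goal}.} In the same way,
$$\zeta^{1/\beta}=c\int_0^\infty\psi(\zeta/s)\,s^{1/\beta}\frac\zeta{s+\zeta}\,\frac{ds}s,$$
so Lemma \ref{square} gives
\begin{equation}\label{Ynorm}
\|Y^{1/\beta}\|^2\lesssim\int_0^\infty s^{2/\beta}\Big\|\frac Y{s+Y}\Big\|^2\frac{ds}s .
\end{equation}
The range $s<1$ contributes a bounded amount, by \eqref{bip}. For $s_j\le s<s_{j+1}$, write $Y=Y_j+Z$ with $Z=\sum_{k>j}s_kw_k$. Then
$$\frac Y{s+Y}=\frac{Y_j}{s+Y}+\Big(1-\frac{Y_j}{s+Y}\Big)\frac Z{s+Z}.$$
We have $\|Y_j\|_\MM\lesssim s$ and $\|Y_j\|\lesssim1+\sum_{k\le j}s_kc_k^{1/2}$. Moreover, $s/(s+Z)$ is a contractive multiplier, so \eqref{ident} gives $\|Z/(s+Z)\|^2\le2Z(x_0)/s$. Put $d_k=2^kc_k^{1/2}$. Since $s^{2/\beta}\simeq4^j$, the integral over $s\ge1$ in \eqref{Ynorm} is at most a constant times
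$$\sum_{j\ge0}\Big(2^{-j(\beta-1)}+\sum_{k\le j}2^{-(j-k)(\beta-1)}d_k\Big)^2+\sum_{j\ge0}\sum_{k>j}2^{-(k-j)(2-\beta)}d_k^2 .$$
Because $1<\beta<2$, this is $\lesssim1+\sum_kd_k^2\lesssim1$.
\end{proof}

If $f\in\HH\otimes\ell^2$, then $M_f$ is densely defined and $[f]_2=\|f\|$. The last two propositions therefore give the following.

\begin{corollary}\label{majH}
Let $1<\beta<2$. For every $f\in\HH\otimes\ell^2$ there is $W\in\WW_\beta$ with $\|f/W\|_\MM\lesssim\|f\|$.
\end{corollary}

\section{Proof of Theorem \ref{three}}

\begin{proof}[Proof of Theorem \ref{three}]
By Propositions \ref{CSI} and \ref{majorant}, $\|h\|_{O_p}\lesssim\|h\|_{C_p}\lesssim[h]_p$. It remains to show that $[h]_p\lesssim1$ when $\|h\|_{O_p}<1$.

Put $a=2/p$ and $n=\lceil p/2\rceil$, so that $(n-1)a<1$. Choose $\beta\in(1,2)$ with $(n-1)a<\beta/2$. There is $V\in\WW$ with $\|hV^{-a}\|_\MM\le1$. Corollary \ref{majH} gives $W\in\WW_\beta$ with $\|V/W\|_\MM\lesssim1$. By Lemma \ref{lines},
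$$h=\varphi W^a,\qquad\|\varphi\|_\MM\lesssim1 .$$

Suppose first that $W\in\WW_\beta^0$. Then $T=M_h$ is bounded. Write $|f|_\alpha=\|W^\alpha f\|$. Clearly $|Tf|_\alpha\lesssim|f|_{\alpha+a}$ for every $\alpha$. If $\alpha\ge0$ and $\alpha+a<\beta/2$, then Lemma \ref{kato}, used twice, gives
$$|T^*f|_\alpha\simeq\|M_{W^\alpha}^*T^*f\|=\|M_\varphi^*M_{W^{\alpha+a}}^*f\|\lesssim|f|_{\alpha+a}.$$
Now $\||T|^nf\|=\|\cdots TT^*Tf\|$, with $n$ alternating factors of which the rightmost is $T$. We remove the factors from the left, using $\alpha=(i-1)a$ for the $i$-th one. The operator $T^*$ occurs only for $i\le n-1$, and there $ia<\beta/2$. Hence
$$\||T|^nf\|\lesssim\|W^{na}f\|.$$
For small $\delta>0$ it follows that $\|(\delta+|T|)^nM_{W^{-na}}\|\lesssim1$. By \eqref{bip}, the operator-valued function
$$z\mapsto e^{z^2}(\delta+|T|)^{nz}M_{W^{-naz}}$$
has norm $\lesssim1$ on both boundary lines of the strip $0\le\Re z\le1$. It is bounded and holomorphic in the strip, so the same bound holds at $z=p/(2n)$. That is, $\|(\delta+|T|)^{p/2}M_{1/W}\|\lesssim1$. Applying this operator to the vector $W$, we find
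$$[h]_p^{p/2}=\||T|^{p/2}1\|\lesssim\|W\|\le1 .$$

For general $W=Y^{1/\beta}\in\WW_\beta$, put
$$W_\varepsilon=\Big(\frac Y{1+\varepsilon Y}\Big)^{1/\beta},\qquad m_\varepsilon=(1+\varepsilon Y)^{-a/\beta},\qquad h_\varepsilon=m_\varepsilon h=\varphi W_\varepsilon^a .$$
By \eqref{bip}, $W_\varepsilon\in\WW_\beta^0$, and the $m_\varepsilon$ are contractive multipliers that tend to $1$ pointwise. Thus $[h_\varepsilon]_p\lesssim1$. The domain of $M_h$ contains $m_\varepsilon\HH$ for every $\varepsilon$, so it is dense.

Fix $t>0$. Clearly $\Gamma_{h_\varepsilon}(t)\le\Gamma_h(t)$. The minimizers for $\Gamma_{h_\varepsilon}(t)$ are bounded in $\HH$. Passing to a weak limit and using lower semicontinuity, we get $\Gamma_h(t)\le\liminf_{\varepsilon\to0}\Gamma_{h_\varepsilon}(t)$. Hence $\Gamma_{h_\varepsilon}(t)\to\Gamma_h(t)$.

The functions $\lambda\mapsto t^2/(t^2+\lambda^2)$, $t>0$, span a dense subspace of $C_0[0,\infty)$. So by \eqref{gamma}, the probability measures $\sigma_{h_\varepsilon}$ converge vaguely to $\sigma_h$. Therefore $[h]_p\le\liminf_{\varepsilon\to0}[h_\varepsilon]_p\lesssim1$.
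\end{proof}

Combining Theorem \ref{three} with the last assertion of Proposition \ref{majorant}, we obtain the following.

\begin{corollary}\label{bounded}
Let $0<p<\infty$ and $1<\beta<2$. For every $h\in\MM$ there is $W\in\WW_\beta^0$ with $\|hW^{-2/p}\|_\MM\lesssim\|h\|_{O_p}$.
\end{corollary}

\section{The spaces $O_p$}

It is immediate from the definition that
$$\|\varphi h\|_{O_p}\le\|\varphi\|_\MM\|h\|_{O_p},\qquad|h(x)|\le k(x,x)^{1/p}\|h\|_{O_p},$$
and that $\|W^{2/p}\|_{O_p}\le1$ for $W\in\WW$. If $h=\varphi W^{2/p}$ with $\varphi\in\MM$ and $W\in\WW$, we call
\begin{equation}\label{trunc}
h_\varepsilon:=h\,(1+\varepsilon W)^{-2/p}
\end{equation}
the \emph{truncations} of $h$. By \eqref{bip}, each of them belongs to $\MM$ and is the product of $h$ with a contractive multiplier. They tend to $h$ pointwise.

\begin{lemma}\label{basic}
Let $0<p,s<\infty$ and $1/q=1/p+1/s$.

{\rm(a)} $O_2=\HH$ and $O_1=\HH^1$, with equivalent norms.

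{\rm(b)} $\|f+g\|_{O_p}\lesssim\|f\|_{O_p}+\|g\|_{O_p}$ and $\|fg\|_{O_q}\lesssim\|f\|_{O_p}\|g\|_{O_s}$. In particular, $O_p\subset O_q$.

{\rm(c)} If $h_j\to h$ pointwise, then $\|h\|_{O_p}\lesssim\sup_j\|h_j\|_{O_p}$.

{\rm(d)} $\MM$ is dense in $O_p$.
\end{lemma}

\begin{proof}
(a) The inclusions $O_2\subset\HH$ and $O_1\subset\HH^1$ are clear, and $\HH\subset O_2$ by Corollary \ref{majH}. Let $h=\sum_nf_ng_n$ with $\|f_n\|=\|g_n\|$ and $\sum_n\|f_n\|^2\le2\|h\|_{\HH^1}$. Take $W$ from Corollary \ref{majH} for the column $(f_n,g_n)_n$. Then $hW^{-2}=\sum_n(f_n/W)(g_n/W)$. By Theorem \ref{CR}, its multiplier norm is $\lesssim\|h\|_{\HH^1}$.

(b) Given $W_1,W_2\in\WW$, apply Corollary \ref{majH} to the pair $(W_1,W_2)$. By Lemma \ref{lines}, the resulting $W\in\WW$ satisfies $\|W_i^cW^{-c}\|_\MM\le C_c$ for $i=1,2$ and all $c>0$. Both inequalities follow. For the inclusion, take $g=1$.

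(c) Suppose that $\|h_jW_j^{-2/p}\|_\MM\le L$ with $W_j\in\WW$. Put $V_j=(1+W_j)/2$. By \eqref{bip}, $\|h_jV_j^{-2/p}\|_\MM\le2^{2/p}L$. A subsequence of $(V_j)$ converges weakly, and hence pointwise, to some $V$. Since $\Re V\ge\frac12$, we have $V\in\WW$. By lower semicontinuity, $\|hV^{-2/p}\|_\MM\le2^{2/p}L$.

(d) Let $h=\varphi W^a$ with $a=2/p$, and put $m_\varepsilon=1-(1+\varepsilon W)^{-a}$. Then $h-h_\varepsilon=m_\varepsilon h$, $\|m_\varepsilon\|_\MM\le2$, and $\|m_\varepsilon W\|\to0$. Choose $V_\varepsilon\in\WW$ with $\|m_\varepsilon W/V_\varepsilon\|_\MM\lesssim\|m_\varepsilon W\|$. With $c=\min(a,1)$, Lemma \ref{lines} gives
$$\|m_\varepsilon W^c\|_{O_{2/c}}\le\|m_\varepsilon W^cV_\varepsilon^{-c}\|_\MM\lesssim\|m_\varepsilon W\|^c\to0 .$$
Multiplying by $\varphi W^{a-c}$, and using (b) if $a>c$, we get $\|m_\varepsilon h\|_{O_p}\to0$.
\end{proof}

The next proposition is where we use the absorption argument of \cite{OP}. Part (a) corresponds to the upper triangle trace inequality in \cite[Theorem 6.6]{OP}.

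\begin{proposition}\label{trace}
Let $b:X\to\CC$.

{\rm(a)} If $0<p,s<\infty$, $1/q=1/p+1/s$ and $1<\beta<2$, then
$$\|b\|_{O_p}\simeq\sup_{W\in\WW_\beta^0}\|bW^{2/s}\|_{O_q}.$$

{\rm(b)} If $0<q<\infty$, then $\|b\|_\MM\simeq\sup_{W\in\WW}\|bW^{2/q}\|_{O_q}$.
\end{proposition}

\begin{proof}
In either case let $K$ denote the supremum. Lemma \ref{basic} shows that $K$ is dominated by the left side. For the converse we may assume that $0<K<\infty$. Taking $W=1$, we see that $b\in O_q$. Replacing $b$ by a truncation \eqref{trunc} does not increase $K$. So, by Lemma \ref{basic}(c) and lower semicontinuity, we may assume that $b\in\MM$. The left side is then finite, and we call it $L$.

(a) By Corollary \ref{bounded}, there is $W\in\WW_\beta^0$ such that $\varphi=bW^{-2/p}$ satisfies $\|\varphi\|_\MM\lesssim L$. We use this $W$ as the weight. Since $\|bW^{2/s}\|_{O_q}\le K$, there is $V\in\WW$ with
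$$\|\varphi W^{2/q}V^{-2/q}\|_\MM=\|bW^{2/s}V^{-2/q}\|_\MM\le2K .$$
Lemma \ref{lines}, with $c=2/p$ and $d=2/q$, now gives
$$L\le\|bV^{-2/p}\|_\MM=\|\varphi W^{2/p}V^{-2/p}\|_\MM\lesssim L^{1-q/p}K^{q/p}.$$
Hence $L\lesssim K$.

(b) By Corollary \ref{majH}, $L\lesssim\sup_{W\in\WW}\|bW\|$. If $q>2$, write $bW=(bW^{2/q})W^{1-2/q}$. Then Lemma \ref{basic} gives $\|bW\|\lesssim K$.

If $q\le2$, choose $V\in\WW$ with $\|bW^{2/q}V^{-2/q}\|_\MM\le2K$. By Lemma \ref{lines},
$$\|bW\|\le\|bW/V\|_\MM\lesssim L^{1-q/2}K^{q/2}.$$
Thus $L\lesssim L^{1-q/2}K^{q/2}$, and again $L\lesssim K$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first compute two complex interpolation scales.

\begin{proposition}\label{complex}
Let $(Z,p_1)$ be either $(\HH,2)$ or $(\MM,\infty)$. If $0<\theta<1$ and $1/p=(1-\theta)+\theta/p_1$, then $[\HH^1,Z]_\theta=O_p$, with equivalent norms.
\end{proposition}

\begin{proof}
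Put $\nu(z)=2(1-z)+2z/p_1$, so that $\nu(\theta)=2/p$.

Let $h\in\MM$. By Corollary \ref{bounded}, $h=\varphi W^{2/p}$ with $W\in\WW_{3/2}^0$ and $\|\varphi\|_\MM\lesssim\|h\|_{O_p}$. The function
$$F(z)=e^{(z-\theta)^2}\varphi W^{\nu(z)}$$
is entire with values in $\MM$. It vanishes at infinity in the strip $0\le\Re z\le1$, and $F(\theta)=h$. By \eqref{bip},
$$\|F(iy)\|_{\HH^1}+\|F(1+iy)\|_Z\lesssim\|\varphi\|_\MM .$$
Hence $\|h\|_{[\HH^1,Z]_\theta}\lesssim\|h\|_{O_p}$. This bound extends to all of $O_p$ by Lemma \ref{basic}(d), since the interpolation space is complete and point evaluations are continuous on both spaces.

Conversely, let $h=F(\theta)$, where $F$ is an admissible function for the couple $(\HH^1,Z)$ with norm at most $1$. Let $\omega_0$ and $\omega_1$ be the parts of harmonic measure at $\theta$ on the lines $\Re z=0$ and $\Re z=1$. For a Banach space $E$, the space $L^1(\omega_0;E)$ is the projective tensor product of $L^1(\omega_0)$ and $E$. We can therefore write, for almost every $y$,
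$$F(iy)=\sum_n\lambda_n(y)f_ng_n,\qquad\|\lambda_n\|_{L^1(\omega_0)}=1,\quad\sum_n\|f_n\|^2=\sum_n\|g_n\|^2\le2 .$$
If $Z=\HH$, we write likewise
$$F(1+iy)=\sum_n\mu_n(y)\rho_n\tilde f_n,\qquad\|\mu_n\|_{L^1(\omega_1)}=1,\quad\rho_n=\|\tilde f_n\|,\quad\sum_n\rho_n^2\le2 .$$
If $Z=\MM$, we put $\tilde f_n=0$. Take one $W\in\WW$ from Corollary \ref{majH} for the whole column $(f_n,g_n,\tilde f_n)_n$, and set
$$G(z)=e^{(z-\theta)^2}F(z)W^{-\nu(z)}.$$
At each point of $X$, this is bounded and holomorphic in $z$, and continuous up to the boundary of the strip. Hence, pointwise on $X$,
\begin{equation}\label{poisson}
hW^{-2/p}=\int G(iy)\,d\omega_0(y)+\int G(1+iy)\,d\omega_1(y).
\end{equation}

The first integral in \eqref{poisson} equals
$$\sum_nm_n\frac{f_n}W\frac{g_n}W,\qquad m_n=\int\lambda_n(y)e^{(iy-\theta)^2}W^{2-\nu(iy)}d\omega_0(y).$$
The exponent $2-\nu(iy)$ is purely imaginary, so $\|m_n\|_\MM\lesssim1$ by \eqref{bip}. By Theorem \ref{CR}, this sum has multiplier norm $\lesssim1$.

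If $Z=\HH$, the second integral in \eqref{poisson} has the form $\sum_n\tilde m_n\rho_n\tilde f_n/W$ with $\|\tilde m_n\|_\MM\lesssim1$. Its multiplier norm is $\lesssim1$ by the Cauchy--Schwarz inequality. If $Z=\MM$, then $\|G(1+iy)\|_\MM\lesssim1$ directly. In both cases $\|h\|_{O_p}\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{three}, it is enough to show that $\HH^p=O_p$ with equivalent norms. For $p=1$ and $p=2$ this is Lemma \ref{basic}(a). For $1<p<2$ it follows from Theorem \ref{scale} and Proposition \ref{complex}.

Let $p>2$ and put $\alpha=1-2/p$, so that $2/p'=1+\alpha$. Fix $\beta\in(1,2)$ with $\alpha<\beta/2$. Both $\HH^p$ and $O_p$ are contained in $\HH$, so let $b\in\HH$. By Theorem \ref{scale} and the case already proved,
$$\|b\|_{\HH^p}\simeq\|b\|_*:=\sup\big\{|\langle f,b\rangle|:\ f\in\HH,\ \|f\|_{O_{p'}}\le1\big\}.$$
We claim that
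\begin{equation}\label{dual}
\|b\|_*\simeq\sup_{W\in\WW_\beta^0}\|M_{W^\alpha}^*b\| .
\end{equation}
If $W\in\WW_\beta^0$ and $g\in\HH$, then $\|W^\alpha g\|_{O_{p'}}\lesssim\|g\|$ by Lemma \ref{basic}. Hence $|\langle g,M_{W^\alpha}^*b\rangle|\lesssim\|g\|\|b\|_*$, which is one half of \eqref{dual}.

For the other half, let $f\in\MM$. By Corollary \ref{bounded}, $f=\varphi W^{1+\alpha}$ with $W\in\WW_\beta^0$ and $\|\varphi\|_\MM\lesssim\|f\|_{O_{p'}}$. Then
$$|\langle f,b\rangle|=|\langle\varphi W,M_{W^\alpha}^*b\rangle|\lesssim\|f\|_{O_{p'}}\|M_{W^\alpha}^*b\|.$$
Since $\MM$ is dense in $\HH$ and $\|f\|_{O_{p'}}\lesssim\|f\|$, this proves \eqref{dual}.

By Lemma \ref{kato}, the right side of \eqref{dual} is comparable to $\sup_{W\in\WW_\beta^0}\|W^\alpha b\|$. By Proposition \ref{trace}(a), with $q=2$ and $s=2/\alpha$, this is comparable to $\|b\|_{O_p}$.
\end{proof}

\section{Proofs of Theorems \ref{jones} and \ref{mult}}

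\begin{proof}[Proof of Theorem \ref{jones}]
The statement about the complex method follows from Proposition \ref{complex}, since $O_p=\HH^p$. For the real method, let
$$E(t)=\inf\{\|h-m\|_{\HH^1}:\ \|m\|_\MM\le t\}.$$
By the description of real interpolation spaces as approximation spaces \cite[Section 7.1]{BL},
$$\|h\|_{(\HH^1,\MM)_{\theta,p}}^p\simeq\int_0^\infty E(t)\,t^{p-2}dt .$$

Suppose that $h=g+m$ with $g\in\HH^1$ and $\|m\|_\MM\le t$. Let $u_t$ be the function given by Lemma \ref{cutoff} for $g$. Then $\|u_th\|_\MM\le2t$ by \eqref{column}. Hence, by \eqref{gamma} and Theorem \ref{main},
$$C_h(2t)\le\|1-u_t\|^2\le\Gamma_g(t)\le[g]_1/t\lesssim\|g\|_{\HH^1}/t .$$
Thus $C_h(2t)\lesssim E(t)/t$, and so $\|h\|_{C_p}^p\lesssim\int_0^\infty E(t)t^{p-2}dt$.

Conversely, let $h=\varphi W^a$ with $a=2/p<2$, $\|\varphi\|_\MM\le1$ and $W\in\WW$. Put
$$F(\zeta)=\frac{1+3\zeta}{(1+\zeta)^3},\qquad\eta(\zeta)=\frac{\zeta^{a/2}}{1+\zeta},\qquad m_s=hF(W/s).$$
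By \eqref{vN}, $\|m_s\|_\MM\le Ks^a$, where $K=\sup_{\CC_+}|\zeta^aF(\zeta)|<\infty$. Since $1-F(\zeta)=\zeta^2(3+\zeta)/(1+\zeta)^3$, we have
$$h-m_s=s^{a-2}\varphi\,\frac{3s+W}{s+W}\,\big(\eta(W/s)W\big)^2 .$$
Hence $E(Ks^a)\le3s^{a-2}\|\eta(W/s)W\|^2$. Substituting $t=Ks^a$ and using Lemma \ref{square}, we get
$$\int_0^\infty E(t)\,t^{p-2}dt\lesssim\int_0^\infty\|\eta(W/s)W\|^2\frac{ds}s\lesssim1 .$$
Theorems \ref{main} and \ref{three} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
We use that $\HH^r=O_r$ for all $1\le r<\infty$. The inequality in (i) is Lemma \ref{basic}(b), and the factorization is $\varphi W^{2/q}=(\varphi W^{2/p})W^{2/s}$. A pointwise multiplier between two of these spaces is a bounded operator, by the closed graph theorem. So (ii) follows from (i) and Proposition \ref{trace}. Finally, $M_\varphi$ is bounded on $\HH^{s'}$, and (iii) follows from the duality in Theorem \ref{scale}.
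\end{proof}

\section{The Dirichlet space}

In this section $\HH=\DD$, and $dA$ is normalized area measure. We use the theorem of \cite{ARSW1}: under the pairing $f(0)\overline{b(0)}+\int_{\mathbb D}f'\overline{b'}\,dA$, the dual of $\DD\odot\DD$ is the space $\mathcal X$ of holomorphic functions $b$ with
$$\|b\|_{\mathcal X}:=|b(0)|+\sup_{\|f\|\le1}\|fb'\|_{L^2(dA)}<\infty .$$
For such $b$ we have
\begin{equation}\label{realtrace}
\|\chi b'\|_{L^2}\lesssim\|b\|_{\mathcal X}\|\chi\|_{W^{1,2}},\qquad\chi\in W^{1,2}(\mathbb D).
\end{equation}
To see this, write $\chi=f+\bar g+\chi_0$ with $f,g\in\DD$ and $\chi_0\in W^{1,2}_0(\mathbb D)$, all three with norm $\lesssim\|\chi\|_{W^{1,2}}$. The first two terms are handled by the definition of $\mathcal X$. The third is handled by Hardy's inequality, because $|b'(z)|\lesssim\|b'\|_{L^2}/(1-|z|)$.

\begin{proof}[Proof of Theorem \ref{dirichlet}]
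Let $h\in\DD\odot\DD$, and take $u_t$ from Lemma \ref{cutoff}. Then $|u_t|\le1$ and $|u_th|\le t$ on $\mathbb D$, and
$$u_t^2h'=u_t(u_th)'-(u_th)u_t'.$$
Using $\chi=1-u_t^2$ in the definition of $S$, we obtain
$$S(t^{-2}|h'|^2)\lesssim\|1-u_t\|^2+t^{-2}\|u_th\|^2=\Gamma_h(t).$$
By \eqref{gammaformula} and Theorem \ref{main}, the integral of the left side is $\lesssim\|h\|_{\DD\odot\DD}$. Clearly also $|h(0)|\le\|h\|_{\DD\odot\DD}$.

Conversely, let $h$ be holomorphic and nonconstant, with $L=\int_0^\infty S(t^{-2}|h'|^2)\,dt<\infty$. For $k\in\mathbb Z$, put $S_k=S(4^{-k}|h'|^2)$ and let $\chi_k$ be a minimizer for $S_k$. Then $\sum_k2^kS_k\le2L$, and
$$\|\chi_k\|_{W^{1,2}}^2\le S_k,\qquad\|(1-\chi_k)h'\|_{L^2}^2\le4^kS_k .$$
It follows that, almost everywhere, $\chi_k\to0$ as $k\to+\infty$ and $\chi_k\to1$ as $k\to-\infty$. Therefore
$$1=\sum_k(\chi_k-\chi_{k+1})=\sum_k\big[\chi_k(1-\chi_{k+1})-\chi_{k+1}(1-\chi_k)\big]\quad\text{a.e.}$$
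By the Cauchy--Schwarz inequality and \eqref{realtrace}, for $b\in\mathcal X$,
\begin{equation}\label{pair}
\int_{\mathbb D}|h'||b'|\,dA\lesssim\|b\|_{\mathcal X}\sum_k2^k(S_kS_{k+1})^{1/2}\lesssim L\|b\|_{\mathcal X}.
\end{equation}
In particular, $h'\in L^1(dA)$.

Let $h_r(z)=h(rz)$ for $0<r<1$. Then $\int h_r'\overline{b'}\,dA=\int h'\overline{b_r'}\,dA$. Moreover, $\|b_r\|_{\mathcal X}\le\|b\|_{\mathcal X}$, since $b_r$ is an average of rotations of $b$. By \eqref{pair} and duality, $\|h_r\|_{\DD\odot\DD}\lesssim|h(0)|+L$. Letting $r\to1$ and using Lemma \ref{basic}(a) and (c), we obtain the same bound for $h$.
\end{proof}

\end{document}
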